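\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\Apart}{\calA_5^{part}}
\newcommand{\tC}{\tilde C}
\newcommand{\tom}{\tilde\omega}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\zz}{{\mathfrak z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\op}{\operatorname}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\ord}{\op{ord}}
\newcommand{\tr}{\op{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
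\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{The Prym map at the boundary, and the moving slope of $\calA_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moving slope of the moduli space of principally polarized
abelian sixfolds equals $50/7$. This determines its cone of moving divisors, and
identifies its minimal model with the Proj of the ring of Siegel modular forms
of slope $50/7$. The proof describes the boundary of the bicanonical divisor as
a rank two theta divisor on the universal Prym variety over $\calR_6$.
\end{abstract}
\maketitle

\section{Introduction}
Much of the birational geometry of the moduli space $\calA_g$ of complex
principally polarized abelian varieties is encoded in two numbers. The rational
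Picard group of the perfect cone compactification $\overline{\calA_g}$ is spanned
by the Hodge class $L$ and the boundary $D$, and the class $aL-bD$ is said to
have slope $a/b$. The {\em effective slope} is the infimum of the slopes of
effective divisors with $a,b>0$. The {\em moving slope} is the corresponding
infimum for linear systems without fixed components.

The effective slope has been studied since the work of Tai \cite{tai}, Freitag,
and Mumford showing that $\calA_g$ is of general type for $g\ge7$. Salvati Manni
computed it for $g=4$. Grushevsky and Salvati Manni \cite{gsm} used the Prym map
to confine it to a short interval for $g=5$, and its value $54/7$ was then found
in \cite{fgsv}. Bakker and Grushevsky \cite{bg} proved that it has order $1/g$
for large $g$. For $g=6$, Farkas and Verra \cite{fv} obtained a lower bound from
curves sweeping out the boundary, and Dittmann, Salvati Manni, and Scheithauer
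\cite{dss} constructed a cusp form $F$ of weight $14$ and vanishing order $2$.
Recently Wang \cite{wang} proved that $F$ has minimal slope, that $\calA_6$ has
Kodaira dimension zero, and that it has a unique minimal model.

The polarization of this minimal model is given by the moving slope.
Grushevsky, Ibukiyama, Mondello, and Salvati Manni \cite{gims} found a
differential operator which, for $g=2,3,4$, turns the form of minimal slope into
a form realizing the moving slope. Applied to $F$ it gives slope $43/6$, and Wang
showed that the moving slope of $\overline{\calA_6}$ is a rational number in the
interval $(7,43/6]$. In this paper we compute this number. It is not the one
produced by the differential operator.

\begin{thm}\label{thm:main}
The moving slope of $\overline{\calA_6}$ is equal to $\dfrac{50}{7}$.
\end{thm}

Denote by $M_k[b]$ the space of Siegel modular forms of genus $6$ and weight $k$
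that vanish to order at least $b$ at the boundary.

\begin{cor}\label{cor:main}
Every form in $M_k[b]$ is divisible by $F^j$ for some $j\ge(50b-7k)/2$. The
minimal model of $\calA_6$ is
$$
 \op{Proj}\ \bigoplus_{n\ge0}M_{50n}[7n].
$$
\end{cor}

Both inequalities in theorem \ref{thm:main} are proved on the intersection of $D$
with the divisor of $F$. We identify its pullback under the Prym map with the
theta divisor of the Mukai bundle (theorem \ref{thm:theta}). This divisor is
swept out by pencils of contact curves of slope $50/7$, which gives the lower
bound by the method of \cite{fv}. The upper bound is the main point. We use the
spinor bundle of a quadric threefold to show that $50L-7D$ is non-negative on
general curves in the theta divisor, even after subtracting $34$ times the
exceptional divisor over the origin (theorem \ref{thm:ineq}). We then show that
this is precisely the correction imposed by the flips of $\overline{\calA_6}$.

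\smallskip
Throughout, $X:=\overline{\calA_6}$, $\mu$ is its moving slope, and
$Z\sim14L-2D=2K_X$ is the divisor of $F$, which is prime \cite{gims}. Let
$\calX\to\Apart$ be the universal semiabelian variety over the partial
compactification of torus rank at most one. It maps to $D$, and we denote by
$Y\subset\calX$ the pullback of $Z$. This is the divisor of the leading
Fourier--Jacobi coefficient $\phi$ of $F$. The Fourier coefficient of $F$ at the
lattice $E_6(2)$ is non-zero \cite{dss}. As $E_6$ contains $A_2$ and has a basis
of minimal vectors, $Z$ contains no boundary stratum of codimension at most
three. So $Z\cap D$ and $Y/\pm1$ have the same normalization in codimension one.

We use the following results of the preprint \cite{wang}, the second of which
relies on a computer calculation.
\begin{itemize}
\item[(W1)] The minimal model program for the terminal $\QQ$-factorial variety
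$X$ consists of flips $X\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X'$,
followed by the contraction of $Z$. This contraction is defined by $\mu L-D$, and
$7<\mu\le43/6$.
\item[(W2)] On a general abelian fivefold, $\phi\in H^0(4\Theta)$ has
multiplicity $10$ at the origin. Its projectivized tangent cone $T\subset\PP^4$
has a smooth plane section, so is integral and normal. It is singular along $27$
distinct Prym-canonical curves.
\item[(W3)] The form $F$ has multiplicity two along the Prym locus. On a general
pencil of genus $7$ curves on a general Nikulin surface, $L$ and $D$ have degrees
$6$ and $44$. The conormal bundle of the Prym locus restricts to this pencil as
$I_2\otimes\calO(2)$, where $I_2$ is the space of quadrics containing the surface
in $\PP^5$.
\end{itemize}

\section{Prym curves of genus six and the Mukai bundle}
Let $V$ be a vector space of dimension five, and let $E$ be the tautological rank
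two quotient of $V$ on the Grassmannian of lines in $\PP(V^*)$. Let $S$ be a
two-dimensional linear section of the Grassmannian with at worst du Val
singularities. It is a quintic del Pezzo surface, with $h:=\det E=-K_S$. By
Bott's theorem, $E(-m)$ for $1\le m\le5$ and $\Sym^2E(-m)$ for $1\le m\le6$ have
no cohomology on the Grassmannian. The Koszul complex then gives, for every
$C\in|2h|$,
\begin{equation}\label{bott}
\begin{gathered}
 H^*(S,E^*)=H^*(S,\Sym^2E^*)=0,\qquad H^*(S,\op{End}E)=\CC,\\
 H^0(C,E)=V,\qquad H^*(C,\Sym^2E)=\Sym^2V.
\end{gathered}
\end{equation}
A smooth $S$ has five pencils of conics $|\cc_i|$. Every line is a component of
a conic, and $E$ is an extension of $\calO(h-\cc_i)$ by $\calO(\cc_i)$.

We call an integral nodal $C\in|2h|$ a {\em Mukai curve}. Such a curve determines
$S$. By \cite{mukai}, a smooth curve of genus six is a Mukai curve unless it is
hyperelliptic, trigonal, bielliptic, or a plane quintic. On a smooth Mukai curve
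$E$ is stable, and the $g^1_4$'s are cut out by the conics.

Let $p:\overline{\calR_6}\dashrightarrow\Apart$ be the Prym map. We write
$\pi:\tC\to C$ for the double cover defined by $(C,\eta)$, $\iota$ for its
involution, and $\tom=\pi^*\omega$ for its dualizing sheaf. Denote by
$\calR\subset\overline{\calR_6}$ the open substack where $C$ is a Mukai curve
with at most two nodes, $\tC$ is integral, and the Prym variety has torus rank at
most one. Its boundary divisors are $\Delta_0'$ and $\Delta_0^{ram}$. Let
$\lambda_1$ be the Hodge class of $C$, and let $\lambda=c_1(\EE)$ be that of the
Prym. By \cite{gsm},
\begin{equation}\label{pull}
 \lambda=p^*L=\lambda_1-\tfrac14\delta_0^{ram},\qquad p^*D=\delta_0'.
\end{equation}

\begin{lm}\label{lm:cover}
The general point of any subvariety of $\Apart$ of codimension two lies in
$p(\calR)$. All the preimages of the general point of a divisor lie in $\calR$.
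\end{lm}
\begin{proof}
We first check that the non-Mukai curves have codimension at least two in the
space $\calM_{5,2}/S_2$ of integral one-nodal curves. This space has Picard rank
two and no non-constant units. The curves lying on a smooth $S$ form an open
subset. It is obtained from a $\PP^{12}$-bundle over $S$ by removing two
irreducible divisors (a cusp, or a second node), and dividing by
$\op{Aut}S=S_5$. The invariant Picard rank of the bundle is two. Comparing the
ranks of the groups of units and of the Picard groups, we see that the complement
of this open subset has exactly two divisorial components. Both consist
generically of Mukai curves on a one-nodal $S$, according as the node of $C$ is
or is not the node of $S$. The general integral two-nodal curve is also a Mukai
curve, by a dimension count.

Now take a subvariety of $\overline{\calR_6}$ whose image in $\Apart$ has
dimension at least $13$. Pryms of trigonal curves are Jacobians. So if its
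general point is not in $\calR$, then $\tC$ is reducible, while $C$ has at most
two nodes. By the description of these Pryms in \cite{beauville}, those of torus
rank at most one form families of dimension at most $12$, with one exception. In
the exceptional case $C$ is integral with two nodes, and the cover splits over
its normalization. The image is then the divisor of extensions by $\CC^*$ of
Jacobians of genus four. By Recillas' construction, this divisor is also
dominated by the one-nodal curves with trigonal normalization, which are
generically in $\calR$.
\end{proof}

In the universal Prym variety over $\calR$, consider the theta divisor
$$
 \Theta_E:=\{(C,\eta,\xi)\mid H^0(\tC,\pi^*E\otimes\xi)\ne0\},
$$
defined by the determinant of cohomology. Its class on a fiber is $4\Theta$. To a
section $\sigma\in H^0(\pi^*E\otimes\xi)$ we associate
$$
 s:=\sigma\wedge\iota\sigma\in H^0(\omega\otimes\eta),\qquad
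 q:=\sigma\cdot\iota\sigma\in H^0(\Sym^2E)=\Sym^2V.
$$
Any $q\in\Sym^2V$ defines a map $z:E\to E(h)$ on $S$, whose square is the
discriminant $d(q)\in H^0(2h)$. We normalize $z$ so that $d(q)|_C=s^2$ in the
situation above. Viewed as a cotangent vector of the Prym variety, $s$ is the
obstruction to deforming $\sigma$, paired with $\iota\sigma$. Thus a fiber of
$\Theta_E$ is smooth at $\xi$ exactly when $h^0=1$ and $s\ne0$, and then $s$ is
its Gauss map.

\begin{lm}\label{lm:szero}
The $\xi$ admitting some $\sigma\ne0$ with $s=0$ form a locus of dimension at
most $2+a+b$. Here $b$ is the torus rank, and $a$ is $0$ if $S$ is smooth and $1$
otherwise. Consequently $\Theta_E$ contains no fiber, and its fiber over the
general point of any divisor of $\calR$ is reduced.
\end{lm}
\begin{proof}
If $s=0$, then $d(q)$ vanishes on $C$. If $d(q)\ne0$, it is the equation of $C$,
so $\sigma$ can vanish only over the nodes. Since $\sigma$ and $\iota\sigma$ are
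proportional, this leaves finitely many choices for the pullback of $\xi$ to the
normalization.

If $d(q)=0$, then on the minimal resolution of $S$ we have $q=cu^2$, where
$u\in H^0(E(-A))$ has isolated zeros and $c\in H^0(2A)$. Stability gives
$h\cdot A\le2$. The number of zeros of $u$ is $2-h\cdot A+A^2$. This is at most
$2$, and by the Hodge index theorem it is $0$ unless $h\cdot A=0$. Restriction to
an elliptic curve in $|h|$ gives $\dim|2A|\le3$. On a smooth $S$ equality would
force $(2A)^2=2$, which is impossible. The zeros of $c$ and $u$ determine the
divisor of $\sigma$ up to finitely many choices, and the bound follows.

Outside this locus, the tangent space to the stratum $h^0=r$ is annihilated by
all the forms $s$. These span at least $\min(r,2)$ dimensions, because a quadratic
form on a pencil has a zero. This gives the last statement.
\end{proof}

Let $C_q\subset S$ be the curve $d(q)=0$. It parametrizes the lines tangent to the
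quadric $q$ in $\PP(V^*)$. It carries the sheaf
$\theta_q:=\op{coker}(z:E^*\to E)$, with $H^0(\theta_q)=V$. The map $P$ defined
by these sections sends a line to its point of tangency.

\begin{lm}\label{lm:quadrics}
Let $q$ be general in $\PP(\Sym^2V)$, or let $S$ be smooth and $q$ be general in
a hypersurface. Then one of the following holds.
\begin{itemize}
\item[(a)] $q$ has rank $5$, and $C_q$ is smooth.
\item[(b)] $q$ is a general quadric of rank $4$, and $C_q$ is smooth.
\item[(c)] $q$ has rank $5$, and $C_q$ has a single node $x_0$, at which
$q(x_0)\ne0$. The map $P$ embeds $C_q$.
\item[(d)] $q$ has rank $5$, and $C_q$ has a single node $x_0$, at which
$q(x_0)=0$. The linear part of $q$ at $x_0$ is the pencil spanned by two
independent squares, and $P$ embeds the normalization of $C_q$.
\end{itemize}
If $S$ is smooth, and $q$ is general or as in (b), then no conic is everywhere
tangent to $C_q$.
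\end{lm}
\begin{proof}
For $q$ general of rank $4$ or $5$, the curve $C_q$ is smooth by Kleiman's
theorem. For smooth $S$, the total space of the family of lines is a small
resolution of the Segre cubic. The curve $C_q$ is singular exactly if the quadric
is tangent to this threefold or contains one of the lines. These conditions
define two irreducible hypersurfaces. By Bertini's theorem their general members
miss the ten nodes of the cubic, and give (c) and (d).

The lines parametrized by a general conic sweep out a smooth quadric surface.
Tangency means that the discriminant of the $(2,2)$-form cut out on it by $q$ is
a square. This is a condition of codimension two, also among quadrics of rank
$4$, while conics move in one parameter. The finitely many special conics are
transverse to $C_q$ by Kleiman's theorem.
\end{proof}

The next construction transfers cohomology from $\tC$ to $C_q$. Suppose that
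$s\ne0$ and that $q$ is as in lemma \ref{lm:quadrics}, and put
$\calH:=\tom\otimes\xi$. Then $z|_C$ is the composition of the injections
$$
 i:E\to\pi_*\calH,\ \ x\mapsto\sigma\wedge x,\qquad
 j:\pi_*\calH\to E(h),\ \ y\mapsto y\cdot\iota\sigma+\iota y\cdot\sigma.
$$
Their cokernels are dual to each other. So at each point both have length half
the intersection multiplicity of $C$ and $C_q$. Let $\calK\subset E(h)$ be the
preimage on $S$ of the image of $j$. We get exact sequences
\begin{equation}\label{transfer}
 0\to E(-h)\to\calK\to\pi_*\calH\to0,\qquad
 0\to E\xrightarrow{z}\calK\to\theta\to0,
\end{equation}
where $\theta\subset\theta_q(h)$ is torsion-free of rank one on $C_q$, with
$\chi(\theta)=5$. Where $C_q$ is smooth we have $\theta=\theta_q(h-\zz)$, with
$2\zz=C\cap C_q$. By (\ref{bott}),
\begin{equation}\label{corank}
 H^0(\theta)=H^0(\calH)/V,\qquad h^0(E^*\otimes\theta)=h^0(\pi^*E\otimes\xi)-1.
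\end{equation}

\begin{rem}\label{rem:distinct}
If $C$ misses the singular locus of $C_q$, then $\theta$ and $\theta_q$ are not
isomorphic, even on the normalization of $C_q$. Otherwise $\zz$ would be cut out
by a hyperplane. Then $d(q)|_C$ would be the square of a section of $h$, and
$\tC$ would be reducible.
\end{rem}

\begin{lm}\label{lm:noquadric}
If $h^0(\pi^*E\otimes\xi)=1$, then $h^0(\theta)=5$, and the map
$\Sym^2H^0(\theta)\to H^0(\Sym^2\theta)$ is an isomorphism.
\end{lm}
\begin{proof}
By (\ref{corank}), $E^*\otimes\theta$ has no cohomology. If $S$ is smooth, the
bundles $\calO(-\cc_i),\calO,E$ form a full exceptional collection \cite{kn}, so
$\theta$ lies in the category generated by the first six. Since
$\calO(h-\cc_i)$ is a quotient of $E$, the sheaf $\theta(\cc_i-h)$ has $h^0=0$
and $h^1=1$. This determines the multiplicities, and gives a resolution
$$
 0\to\textstyle\bigoplus_i\calO(-\cc_i)\to\calO^{\oplus5}\to\theta\to0.
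$$
Its symmetric square is a resolution of $\Sym^2\theta$. Apart from
$\calO^{\oplus15}$, its terms are sums of $\calO(-\cc_i)$ and of
$\calO(-\cc_i-\cc_j)$ with $i\ne j$. These have no cohomology, which proves the
lemma for smooth $S$.

If $S$ is singular, then $C_q$ is smooth, and $\theta=\omega\otimes\alpha$ with
$\alpha$ of order two. The multiplication map fails to be bijective exactly on
the ramification divisor of $p$. This divisor is irreducible and does not lie
over the Gieseker--Petri divisor \cite{fgsv}, so its general member lies on a
smooth $S$. By the case just treated and semicontinuity, $H^0(E\otimes\alpha)\ne0$
at each of its points. So it does not contain $(C_q,\alpha)$.
\end{proof}

\section{Contact curves, and the lower bound}
We first show that lemma \ref{lm:quadrics} describes everything that happens on
$\Theta_E$ in codimension one.

\begin{lm}\label{lm:contact}
Consider an irreducible family of triples $(C,\eta,C')$, where $(C,\eta)\in\calR$
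and the equation of $C'\in|2h|$ restricts on $C$ to $s^2$, for some
$0\ne s\in H^0(\omega\otimes\eta)$. Assume one of the following.
\begin{itemize}
\item[(i)] The family dominates $\calR$, and for fixed general $(C,\eta)$ the
point $[s]$ moves in at least three dimensions.
\item[(ii)] The family dominates a divisor of $\calR$, and $s$ is general. Over
$\Delta_0'$ we also allow $s$ to be general among the sections vanishing at the
node.
\end{itemize}
Then, for a general member, the curves $C\subset S$ in the family with the same
$C'$ move in at most five dimensions, and in at most four over $\Delta_0'$. If
they move in five dimensions and $C'$ has a node $x_0\in C$, then $C$ is smooth
at $x_0$ and transverse to both branches.
\end{lm}
\begin{proof}
We claim that the general $C'$ is reduced, and has multiplicity at most two along
$C$. Suppose that $C'\ge2A$, with $A$ irreducible of degree $a$. As $C'$ is not
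twice a hyperplane section, we have $a\le4$, and $a\le3$ if $S$ is smooth. The
curve $A$ moves in at most $a-1$ dimensions.

In case (i) we may assume that $H^0(E\otimes\eta)=0$. Indeed, $E$ has a theta
divisor on the Jacobian \cite{raynaud}, which contains the origin, and no divisor
in $|2\Theta|$ contains all the two-torsion points. For a line or a conic $A$ we
have $\calO(A)\subset E$, so $H^0(\eta(A))=0$. By Riemann--Roch,
$h^0(\omega\otimes\eta(-A))=3,1,0$ for $a=1,2,3$. Thus $[s]$ would move in at
most two dimensions, so $C'$ is reduced. Suppose next that $C'$ has multiplicity
at least three at a point of $C$. Then $s$ is a general tangent hyperplane of the
Prym-canonical curve, and has nine distinct zeros. A first order deformation of
$C$ with $C'$ fixed is a section of $\omega^2$ vanishing at these points, so $C$
moves in at most $6$ dimensions. Curves with a triple point form an
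$11$-dimensional family. This is a contradiction, since our family has dimension
at least $18$.

In case (ii) the multiplicity bound is clear from the zeros of $s$. The
Prym-canonical map is birational onto its image. So by the general position
theorem, any four moving zeros of a general $s$ are general points of $C$. This
gives $a-1\ge\min(4,2a)$, which is false. If $s$ vanishes at the node, then $S$
is smooth, and any three moving zeros are general. We get $a-1\ge\min(3,2a)$, or
$a-2\ge\min(3,2a-2)$ if $A$ contains the node, and both are false. The claim is
proved.

By the claim, the double cover of $S$ branched along $C'$ has du Val
singularities over $C$. Its holomorphic two-form therefore pulls back to a
regular form on the family of the normalizations of the curves $\tC$. If
$g\in H^0(\omega^2)$ is a normal vector field of the family, it follows that $g/s$
is a regular anti-invariant one-form on the normalization of $\tC$. This gives the
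bounds five and four.

If the dimension is five, then $g/s$ is an arbitrary section of
$\omega\otimes\eta$. A smooth $C$ tangent to a branch at $x_0$, with intersection
multiplicity $2n\ge4$, would have $\ord_{x_0}g\ge2n-1>n=\ord_{x_0}s$. This is
impossible, as $\omega\otimes\eta$ has no base point. Finally, over
$\Delta_0^{ram}$ the curve $C'$ is smooth at the node of $C$, since $s$ is
general.
\end{proof}

\begin{prop}\label{prop:generic}
The general fiber of $\Theta_E$ is normal. At the general point of $\Theta_E$,
and of any prime divisor in it, we have $h^0(\pi^*E\otimes\xi)=1$ and $s\ne0$,
and $q$ is as in lemma \ref{lm:quadrics}. In cases (c) and (d), either
$x_0\notin C$, or $C$ is smooth at $x_0$ and transverse to both branches.
\end{prop}
\begin{proof}
If $[s]$ is constant along a curve of pairs $(\xi,\sigma)$, then the invariant
one-form $s$ vanishes on the image of this curve. So the image generates a proper
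subgroup of the Prym variety. Over the general point of $\calR$, or of a divisor
other than $\Delta_0'$, the Prym variety is simple. Over $\Delta_0'$ its only
proper connected subgroup is $\CC^*$, and $s$ then vanishes at the node.

Thus lemma \ref{lm:contact} applies to $\Theta_E$, and to every prime divisor in
it on which generically $h^0=1$ and $s\ne0$. At a general point of such a divisor
$\sigma$ does not vanish at all the nodes over a node of $C$, as one sees from the
zeros of $s$. Hence $(C,\eta,q)$ determines $\xi$ up to finitely many choices.
Since $\dim\Theta_E=19$, for smooth $S$ the quadric $q$ moves in at least $13$
dimensions. For singular $S$ it moves in $14$, because $\op{Aut}S$ is then
infinite. In cases (c) and (d) the fibers have dimension five. By lemma
\ref{lm:szero}, it only remains to show that the general fiber of $\Theta_E$
contains no threefold along which $h^0\ge2$.

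Such a threefold would give a four-dimensional family of pairs $(\xi,\sigma)$.
The same argument then shows that $q$ is general. Write
$\theta=\omega\otimes\alpha$ on $C_q$, with $\alpha^2=\calO$. By (\ref{corank}),
$\alpha$ is non-trivial, and $E\otimes\alpha$ has a section. The square of this
section is an element $q'\in\Sym^2V$ whose discriminant vanishes on $C_q$. If
$d(q')=0$, write $q'=cu^2$ as in lemma \ref{lm:szero}. The divisor of $c$ is even
on $C_q$, and it is not a double curve, since $\alpha\ne\calO$. So it consists of
two conics everywhere tangent to $C_q$, contrary to lemma \ref{lm:quadrics}.

Hence $C_{q'}=C_q$ and $\theta=\theta_{q'}$. The $K3$ double cover of $S$ branched
along $C_q$ is the section of the resolved Segre cubic by $q$, and also by $q'$.
Its two hyperplane classes $H,H'$ restrict to $\theta_q,\theta_{q'}$. The classes
$H-h$ and $H'-h$ are anti-invariant, of square $-4$. By the Noether--Lefschetz
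theorem the Picard number is six for very general $q$, so these classes agree up
to sign. Thus $\theta\cong\theta_q$, contrary to remark \ref{rem:distinct}.
\end{proof}

We now record some degrees. Let $B\to\Theta_E$ be a smooth complete curve with
$h^0=1$ generically. After a finite base change we have families
$f:\tilde\calC\to\calC\to B$, a bundle $E$ with $\det E=\omega$, and a line bundle
$\xi$ with $\iota^*\xi=\xi^{-1}$. We also have a line bundle $\nu$ on $B$, and a
section $\sigma$ of $\pi^*E\otimes\xi\otimes\nu$ that is non-zero on each fiber.
We write divisor classes on $B$ for their degrees. Put $v=\deg V$, $c=c_2(E)$, and
$\kappa=\omega^2$. Riemann--Roch for $E$ and $\Sym^2E$ gives $2v=2\lambda_1-c$ and
$6v=3\lambda_1+\kappa-4c$, that is,
\begin{equation}\label{rr1}
 2v=2\lambda_1-c,\qquad \kappa=3\lambda_1+c.
\end{equation}
Let $t$ be the length of the torsion of $R^1f_*(\pi^*E\otimes\xi)$, and let
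$\Delta:=c_2(\pi^*E\otimes\xi\otimes\nu)$. Since $\xi\cdot\tom=0$, we get
\begin{equation}\label{rr2}
 \Theta_E\cdot B=2c-2\lambda_1-2\lambda-\xi^2=2\nu+t,\qquad
 \Delta=2c+20\nu+\xi^2.
\end{equation}

\begin{prop}\label{prop:pencil}
The divisor $\Theta_E$ is swept out by complete curves $B$ such that, for some
$x>0$,
$$
 \lambda=\tfrac72x,\qquad \delta_0'=27x,\qquad \Theta_E\cdot B=-x.
$$
On these curves $\EE$ is a sum of line bundles of degrees
$\frac{3x}2,\frac x2,\frac x2,\frac x2,\frac x2$.
\end{prop}
\begin{proof}
Take a general point of $\Theta_E$, and consider the pencil spanned by $C$ and
$C_q$. Its members $C_0$ are tangent to $C$ at the ten points $\zz$. By lemma
\ref{lm:contact}(i) the singular members of such pencils move in $14$ dimensions,
so they are one-nodal. The $K3$ cover of $S$ induces Prym structures on the
members, with $\omega\otimes\eta=I_{\zz/C_0}(2h)$. As $E^*$ has no cohomology, we
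have for every member
\begin{equation}\label{etatransfer}
 H^0(C_0,E\otimes\eta)=H^0(S,E(h)\otimes I_\zz).
\end{equation}
This space is zero for $C_0=C$. So no member is a Wirtinger curve, since there
$h^0(E\otimes\eta)\ge3$. After a base change of degree $x$ we obtain a curve
$B\to\Theta_E$, with $\xi$ the restriction of $H-h$ and with $q$ constant.

For $C_0\ne C_q$, the sheaf $\theta$ does not depend on $C_0$, so $h^0=1$ by
(\ref{corank}). For $C_0=C_q$ we have
$H^0(\pi^*E\otimes\xi)=H^0(E^*\otimes\theta_q)\oplus H^0(E^*\otimes\theta)$, which
is again one-dimensional by (\ref{bott}). Hence $t=0$. Also $\Delta=0$, because
$q$ has no zeros on $S$.

Since $\omega=h+x$, we have $\lambda_1=6x$ and $v=5x/2$, and so $c=7x$. As $q$ is
constant, $2\nu=-x$. Now (\ref{rr2}) gives $\Theta_E\cdot B=-x$, $\xi^2=-4x$, and
$\lambda=7x/2$. The pencil has $\delta_0'+2\delta_0^{ram}=47x$, so (\ref{pull})
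gives $\delta_0'=27x$. Finally, $\EE$ is a twist of the quotient of
$H^0(I_\zz(2h))\otimes\calO=\calO^{\oplus6}$ by the equation of $C_0$. On the
pencil this quotient is $\calO(1)\oplus\calO^{\oplus4}$.
\end{proof}

\begin{thm}\label{thm:theta}
The pullback of $Y$ to the universal Prym variety over $\calR$ is $\Theta_E$. The
divisor $Y$ is integral and regular in codimension one, and so is $Z$. Moreover,
$\mu\ge50/7$.
\end{thm}
\begin{proof}
The classes of $Y$ and $\Theta_E$ are symmetric, and both equal $4\Theta$ on a
fiber. On the zero section, $Y$ has class $14\lambda-2\delta_0'$, and $\Theta_E$
has class $2c-2\lambda_1-2\lambda$. These agree by (\ref{pull}), (\ref{rr1}), and
Mumford's formula $\kappa=12\lambda_1-\delta_0'-2\delta_0^{ram}$. So the two
classes are equal over $\QQ$.

The curves of proposition \ref{prop:pencil} therefore have $Y\cdot B<0$, and $Y$
contains $\Theta_E$. The difference is pulled back from an effective divisor of
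class zero on $\calR$. It must vanish, as one sees by pushing it forward to
$\calM_6\cup\Delta_0$.

By lemmas \ref{lm:cover} and \ref{lm:szero}, $Y$ contains fibers of $\calX$ only
over a locus of codimension at least three. So every prime divisor in $Y$
dominates $\Apart$ or a divisor in it, and $Y$ is smooth at its general point by
proposition \ref{prop:generic}. The general fiber of $Y$ is normal and ample, and
hence irreducible. A divisor in $Z$ cannot be a complete subvariety of $\calA_6$
\cite{vdg}, so it contains a divisor of $Z\cap D$. Thus $Z$ is also regular in
codimension one.

On the curves $B$ we have $L\cdot B=\frac72x$ and
$D\cdot B=(7L-\frac12Z)\cdot B=25x$. A prime divisor of class $aL-bD$, other than
$Z$, restricts to $Z$ as a non-negative multiple of $D|_Z$ plus an effective
divisor that does not contain the general $B$. Hence $\frac72a-25b\ge0$.
\end{proof}

We also need to understand $Y$ near the zero section. Let $\hat Y$ be the
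normalization of the blowup of $Y$ along the zero section, and let $e$ be the
exceptional divisor.

\begin{lm}\label{lm:origin}
The initial form of $\phi$, viewed as a section of
$\Sym^{10}\EE\otimes\calO(14L-2D)$ on $\Apart$, vanishes along no divisor. In
particular $e$ is prime. Near a general point of $e$, with local equation $\ep$,
we have
$$
 q=y_0^2+\ep^2q_1,\qquad s=\ep s_1,\qquad d\phi=\ep^8s\cdot({\rm unit}).
$$
Here $y_0\in V$ equals $\sigma$ on $e$, and has no zeros on $C$. On $e$ the form
$s_1$ is non-zero, and the pair consisting of $y_0$ and $q_1\in\Sym^2(V/y_0)$ is
general.
\end{lm}
\begin{proof}
Suppose the initial form vanishes along a prime divisor of class $aL-bD$.
Restricting to the curves of proposition \ref{prop:pencil}, we get
$\frac72a-27b\le15+49-54=10$. This excludes the boundary divisor. For an interior
divisor we have $a\le14$ by Freitag's vanishing theorem \cite{freitag}. Then
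$b\le1$, since the effective slope in genus five is $54/7$. So we would have a
modular form of weight at most $2$, or a cusp form of weight $8$ or $10$. In
genus five there are none \cite{py}.

At $\xi=\calO$ we have $H^0(\pi^*E)=V$. So near the origin the cohomology is
computed by a $5\times5$ matrix with determinant $\phi$. Its linear part vanishes,
because $\Lambda^2V$ maps to invariant forms. Its quadratic part has determinant
$T$, and so has corank one at a general point of $T$. Thus the cofactors vanish to
order $8$ along $e$, and $s_1$ is the Gauss map of $T$. The expansion of $q$
follows, since $q$ has rank one on $e$ and is invariant under
$\xi\mapsto\xi^{-1}$.

We claim that the dual variety of $T$ has dimension three. Since $T$ is normal, it
has infinitely many limit tangent hyperplanes at a general point of each of the
$27$ singular curves, by Nobile's theorem. These hyperplanes are tangent to the
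curve, so each curve contributes a surface to the dual variety. If the dual
variety were a surface, its general contact line would meet all $27$ curves, at
distinct points. But along this line the gradient of $T$ is a non-zero form of
degree $9$ times a constant vector. This proves the claim.

Lemma \ref{lm:contact}(i) now applies to the curves $C'=\{d(q)/\ep^2=0\}$ for
points of $e$. These are the pullbacks of the quadrics $q_1$ under the map
$S\dashrightarrow\PP^3$ given by $y_0\wedge V$. So $C'$ moves in at least $13$
dimensions, which means that $(y_0,q_1)$ is general. In particular $q_1$ is
non-degenerate at the two zeros of $y_0$. If $y_0$ vanished at a point of $C$, the
values of $\sigma$ at its two preimages would be $\pm\ep\sigma_1+O(\ep^2)$. Then
$q_1=-\sigma_1^2$ would be degenerate there.
\end{proof}

\section{The main inequality: the spinor bundle}
We call a complete curve in $\hat Y$ {\em general} if it avoids a suitable closed
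subset of codimension two, and is not contained in a suitable divisor. Such a
curve meets each of the finitely many relevant divisors only at general points.

\begin{thm}\label{thm:ineq}
Every general complete curve $B$ in $\hat Y$ satisfies
$$
 \left(L+\tfrac72Z-34e\right)\cdot B\ge0.
$$
\end{thm}

Note that $L+\frac72Z=50L-7D$. The idea of the proof is that the divisor
$\det q=0$ splits into two parts, one of which is the jumping locus of the spinor
bundle. The other part has the class in the theorem.

By lemma \ref{lm:cover} we can lift $B$ to $\calR$, and we use the notation of
(\ref{rr1}) and (\ref{rr2}). We make finite base changes freely. We have
$q\in\Sym^2(V\otimes\nu)$. Let $V_0\subset V\otimes\nu$ be the subsheaf for which
$q\in\Sym^2V_0$ is everywhere non-degenerate. At a point of type (b) it is
obtained by multiplying one basis vector by $\sqrt{\det q}$. At a point of $e$ it
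is spanned by $y_0$ and $\ep V$.

We can write $V_0=\Lambda^2U/\calO$, for a rank four bundle $U$ with a symplectic
form $\langle\ ,\ \rangle$. A point $P$ of the quadric corresponds to a Lagrangian
plane $\Pi_P\subset U$. The spinor bundle $U/\Pi$ has determinant $\calO(1)$, and
the determinant of the map $\Pi_{P'}\to U/\Pi_P$ is the polar form $q(P,P')$.

Put $\calN:=\nu^2(-e)$ and $\calH:=\tom\otimes\xi\otimes\calN$. We now regard $s$
as a section of $\tom\otimes\calN$, which is non-zero on every fiber. The map
$\sigma\wedge:V_0\to\calH$ defines a map $P$ from $\tilde\calC$ to the quadric,
regular away from the $\Delta$ zeros of $\sigma$. By proposition
\ref{prop:generic} these zeros occur only in case (d). They are smooth points of
the fiber, and $\sigma$ vanishes at them simply along the fiber. Let $\calS$ be
the locally free extension of the pullback of the spinor bundle. Then
$\det\calS=\calH$, and we have an exact sequence
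\begin{equation}\label{spinor}
 0\to\calS^*\to U\to\calS\to\calO_{\{\sigma=0\}}\to0.
\end{equation}

The maps $P$ and $\iota P$ agree on the divisor of $s$, and $q(P,\iota P)$ is a
non-zero constant times $s^2$. So the map $\Pi_{\iota P}\to U/\Pi_P$ is $s$ times
an isomorphism. This gives a perfect pairing
$\calS\otimes\iota^*\calS\to\tom\otimes\calN$. On $U$, its anti-invariant part is
a multiple of $s\langle\ ,\ \rangle$, and its invariant part is symmetric. Hence
$\pi_*\calS\otimes\calN^{-1/2}$ carries a perfect $\omega$-valued quadratic form.
By \cite{mumford,sorger}, its cohomology is computed locally on $B$ by a
skew-symmetric matrix.

At the generic point of a fiber we have $U=\Pi_P\oplus\Pi_{\iota P}$. So a section
$w$ of $\calS$ on the fiber is the image of a unique rational $U$-valued function
$\tilde w$ on $C$. Let $\ell$ act by $s$ on $\Pi_{\iota P}$ and by $-s$ on
$\Pi_P$. By the previous paragraph, $s$ times the $\Pi_{\iota P}$-component of
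$\tilde w$ is regular. Taking its anti-invariant and invariant parts, we get
\begin{equation}\label{parts}
 s\tilde w\in U\otimes H^0(\omega\otimes\eta),\qquad
 \ell\tilde w\in U\otimes H^0(\omega).
\end{equation}
On the divisor $\zz$ of $s$, both take values in $\Pi_P$.

\begin{lm}\label{lm:ate}
At a general point of $e$ we have $H^0(\tC,\calS)=U$.
\end{lm}
\begin{proof}
The curve $C'$ of lemma \ref{lm:origin} has nodes at the two zeros of $y_0$. Its
normalization $R$ is a general quadric section of a general cubic surface, and so
is a general curve of genus four. On $\zz$ the coordinate $s_1$ of $P$ vanishes.
There $P$ lies on the quadric surface $q_1$, and $\Pi_P$ is a sum of two lines,
given by the two pencils $\theta_1,\theta_2$ of degree three on $R$.

Suppose $w\notin U$. Then $s\tilde w$ does not vanish on $\zz$. One of its two
components gives sections $a_0,a_1$ of $\omega\otimes\eta$, not both vanishing on
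$\zz$, such that $a_0u_1-a_1u_0$ vanishes on $\zz$. Here $u_0,u_1$ is a basis of
$H^0(\theta_1)$, say.

Lift the $a_i$ to $H^0(S,I_\zz(2h))$, and restrict them to $C'$. We get sections
of $\calO_{C'}(2h-\zz)\cong\calO_{C'}(\zz)$ with the same two properties. So
$a_0u_1-a_1u_0$ is the equation of $\zz$ times a section of $\theta_1$. After
subtracting multiples of that equation from the $a_i$, we may assume that
$a_i=au_i$ on $R$, with $a\ne0$. The $a_i$ descend to $C'$, while $\theta_1$
separates the two preimages of each node. Hence $a$ vanishes at these four points.

Since $h$ minus these four points is $\theta_1+\theta_2$, the bundle
$\theta_2\otimes\alpha$ is effective, where $\alpha=\calO_R(h-\zz)$ has trivial
square. On a general curve of genus four this forces $\alpha=\calO$. To see this,
specialize in $\calR_4$ to a curve with a vanishing theta-null $\theta_2$, and an
$\alpha$ for which $\theta_2\otimes\alpha$ is another even theta characteristic.
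But if $\alpha=\calO$, then $y_0$ gives a section of $E(h-\zz)$ on $C'$. As in
(\ref{etatransfer}) we get $H^0(C,E\otimes\eta)\ne0$, a contradiction.
\end{proof}

It follows that $h^0(\calS)=4$ at a general point of $\hat Y$, and that
$h^0(\calS)$ is even at every point of $B$.

We now work at a point of $B$ outside $e$, and put
$W:=H^0(\theta)=H^0(\calH)/V$. A section $w$ of $\calS$ gives a linear map
$u\mapsto w\wedge u$ from $U$ to $W$. We regard it as an element
$m_w\in U\otimes W$, that is, as a vector of linear forms on $W^*$.

\begin{lm}\label{lm:mw}
On the smooth locus of $C_q$, the section $m_w$ takes values in $\Pi_P$. It
vanishes only if $w\in U$. For any two sections $w,w'$ we have
$\langle m_w,m_{w'}\rangle=0$ in $\Sym^2W$.
\end{lm}
\begin{proof}
Write $[\ ]$ for the map $\Lambda^2U\to V\to E$. On $C$ we have
$z[y\wedge u]=[\ell y\wedge u]$, as one checks by applying $i$. By (\ref{parts}),
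$\ell$ extends to a map $U\to U(h)$ on $S$, where the same identity holds. Also
$\ell\tilde w$ extends to a section $\psi\in U\otimes H^0(S,h)$. Then
$j(w\wedge u)=[\psi\wedge u]$. So by (\ref{transfer}), $m_w(u)$ is the image of
$[\psi\wedge u]$ in $\theta_q(h)$. At a smooth point of $C_q$ this is
$P(\psi\wedge u)$, which vanishes for $u\in\Pi_P$. This proves the first
statement.

If $m_w=0$, then $[\psi\wedge u]$ lies in the image of $z$. So
$[\ell\psi\wedge u]$ vanishes on $C_q$ for all $u$. A tangent line to the quadric
contains non-degenerate skew forms, so $\ell\psi$ vanishes on $C_q$. Thus
$\ell\psi=d(q)u_0$ with $u_0\in U$. Restricting to $C$ gives $\tilde w=u_0$.

By lemma \ref{lm:noquadric}, it remains to show that
$\langle m_w,m_{w'}\rangle$ vanishes in $\Sym^2\theta$. As $\Pi_P$ is Lagrangian,
this is clear if $\theta$ is invertible. Otherwise $\Sym^2\theta$ has torsion of
length one at the node, which records the mixed product of the values on the two
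branches. In case (c) all these values lie in the single plane $\Pi_{P(x_0)}$. In
case (d) with $x_0\notin C$, the expression $P(\psi\wedge u)$ is linear and takes
values in $\Pi_P$ along the whole line $x_0$, which joins the two branches. In
both cases the mixed product vanishes.

In case (d) with $x_0\in C$, the sheaf $\theta$ is invertible. Indeed, it is the
preimage of a line in the two-dimensional fiber of $\theta_q(h)$. This line is a
factor of the derivative of $q$ along $C$. By transversality it differs from the
two lines corresponding to the branches.
\end{proof}

\begin{lm}\label{lm:linear}
Let $y,y':W^*\to U$ be linear maps with $\langle y,y'\rangle=0$ identically. Then
either $y\wedge y'$ is annihilated by a skew form not proportional to
$\langle\ ,\ \rangle$, or there are linear forms $b\ne0$ and $b_1,\dots,b_4$ on
$W^*$, the last four independent, such that each $bb_i$ is a linear function of
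$y\wedge y'$.
\end{lm}
\begin{proof}
We may assume that $y\wedge y'\ne0$ and that $y$ has maximal rank in the pencil.
Let $I$ be the image of $y$. Then $y'(\ker y)\subset I$, and polarizing the
identity gives $y'(\ker y)\subset I^\perp$. If $I$ is isotropic, take a skew form
of rank two whose kernel contains $I$.

Otherwise we can write $y'=Ay+b_4u_0$, with $A:I\to U$ linear. Here either
$b_4=0$, or $I=u_0^\perp$ and $b_4$ is independent of the coordinates of $y$. The
pairing $\langle\,\cdot\,,A\,\cdot\,\rangle$ on $U\times I$ is skew on $I$. Extend
it to a skew form $\beta$ on $U$, and put $b=\beta(u_0,y)$. Then
$\beta(y,y')=-bb_4$. If $bb_4=0$, this gives the first alternative, unless $A$ is
a scalar. In that case we take instead a skew form of rank two with $u_0$ in its
kernel. If $bb_4\ne0$, note that $\langle u_0,y\rangle=0$ and
$\langle u_0,y'\rangle=b$. So $by$ is also a linear function of $y\wedge y'$, and
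we take for $b_1,b_2,b_3$ the coordinates of $y$.
\end{proof}

\begin{prop}\label{prop:torsion}
The torsion of $R^1f_*\calS$ is supported at the points of type (b). At each of
them its length is at most $\ord(\det q)$.
\end{prop}
\begin{proof}
The points of $e$ were treated in lemma \ref{lm:ate}. Suppose that $q$ has rank
five and $h^0(\calS)>4$. By parity we get two independent elements
$m,m'\in U\otimes W$ as in lemma \ref{lm:mw}. On $C_q$ we have
$m\wedge m'=\gamma P$ for some rational section $\gamma$. Recall that $P(C_q)$
lies in no hyperplane.

Suppose $\gamma=0$. By lemma \ref{lm:noquadric}, at most one quadric in
$\PP(W^*)$ contains the image of $C_q$. So either $m\wedge m'$ is a quadric times
a constant bivector, or $m$ and $m'$ are multiples of one constant vector. In both
cases $m$ takes values in a constant Lagrangian plane. This plane then meets every
$\Pi_P$, so $P(C_q)$ lies in a hyperplane, which is false.

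Thus $\gamma\ne0$, and the second alternative of lemma \ref{lm:linear} holds. This
means that a hyperplane in $W$ and a hyperplane in $V$ define the same map on the
normalization $\hat C$ of $C_q$. Let $\hat\theta$ and $\hat\theta_q$ be the line
bundles induced on $\hat C$. We get $\hat\theta-A\sim\hat\theta_q-A'$, where $A$
and $A'$ are fibers, possibly empty, of the maps defined by $W$ and $V$. By lemma
\ref{lm:noquadric}, $W$ embeds $C_q$ or $\hat C$. So $A$ is empty, or a point, or
the preimage $x_1+x_2$ of the node. The same holds for $A'$: use lemma
\ref{lm:quadrics} if $C_q$ is nodal, and compare degrees if it is smooth.

If $C$ misses the singular locus of $C_q$, then $2\hat\theta\sim2\hat\theta_q$. As
$\hat C$ is not hyperelliptic, this gives $A=A'$, contrary to remark
\ref{rem:distinct}. If $x_0\in C$, then
$2\hat\theta-2\hat\theta_q\sim\pm(x_1+x_2)$. This makes $x_1+x_2$ equivalent to
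twice a point, which is again impossible.

Now suppose that we are in case (b), and that $h^0(\calS)>4$. Put
$r=\sqrt{\det q}$. The curve $P(C_q)$ lies on a smooth hyperplane section of the
quadric in $\PP(V_0^*)$. So $U=U_1\oplus U_2$ and
$\Pi_P=\theta_1^{-1}\oplus\theta_2^{-1}$, where the pencils $\theta_i$ come from
the rulings. We have $\theta_1+\theta_2=\theta_q$. Also $2\theta_i=h$, since the
lines meeting a plane of the cone $q$ form a hyperplane section of $S$.

By lemma \ref{lm:noquadric} we have $h^0(\theta-\theta_i)\le1$. Hence
$h^0(\calS)=6$, and we may choose $m\in U_1\otimes W$ and $m'\in U_2\otimes W$.
Their entries span the pencils $D_i+|\theta_i|$, where $D_i\in|\theta-\theta_i|$.

We claim that these four entries are independent. Otherwise $D_1+A_1=D_2+A_2$ for
some $A_i\in|\theta_i|$. Let $k$ be the degree of the common part of $A_1$ and
$A_2$. Then $\theta-\theta_q$ is a difference of two effective divisors of degree
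$k$, and $\theta_1-\theta_2$ is a difference of two effective divisors of degree
$5-k$. Both classes have order two, and one of these degrees is at most two. This
gives a $g^1_4$ with a member that is twice an effective divisor, contrary to the
last statement of lemma \ref{lm:quadrics}.

Modulo $U$, the cohomology of $\calS$ is computed by a skew $2\times2$ matrix. If
the torsion has length greater than $2\ord r$, then both sections extend modulo
$r\mathfrak m$, where $\mathfrak m$ is the maximal ideal. The proof of lemma
\ref{lm:mw} applies over this Artin ring. Put $y=m+m'$ and $y'=m-m'$. By the
claim, $y:W^*\to U$ is surjective. So the identity $\langle y,y'\rangle=0$ gives
$y'=Ay$, where $\beta=\langle\,\cdot\,,A\,\cdot\,\rangle$ is skew, and $A$ is not
a scalar modulo $\mathfrak m$. Then $\beta(y,y')=0$, while $y\wedge y'$ is
generically a unit times $P$. So $\beta$ gives an element of $V_0$, non-zero
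modulo $\mathfrak m$, whose image in $H^0(\theta_q)=V$ vanishes modulo
$r\mathfrak m$. This is impossible, since $V_0\to V$ has elementary divisors
$1,1,1,1,r$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:ineq}]
Let $\tau$ be the length of the torsion of $R^1f_*\calS$, and put
$n:=\deg\calN=2\nu-e$. We have $f_*\calS=U$, which has degree zero. By duality,
$R^1f_*\calS$ has degree $4n+\tau$. By (\ref{spinor}),
$\op{ch}_2(\calS)=\Delta/2$. So Riemann--Roch gives
$$
 -4n-\tau=2(\lambda_1+\lambda)+\tfrac12\Delta-\kappa-10n.
$$
By lemma \ref{lm:origin}, the number of zeros of $\det q$ outside $e$ is
$$
 G=2v+10\nu-8e,
$$
and $t=8e$. Substituting for $\Delta$ from (\ref{rr2}), we get
$$
 G-\tau=2v-\kappa+c+2\lambda_1+2\lambda+\tfrac12\xi^2+8\nu-2e.
$$
Again by (\ref{rr2}), we have $\frac12\xi^2=c-\lambda_1-\lambda-\frac12Z\cdot B$
and $8\nu=4Z\cdot B-32e$. Therefore
$$
 G-\tau=\lambda+\tfrac72Z\cdot B-34e+(2v-\kappa+\lambda_1+2c).
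$$
The last term vanishes by (\ref{rr1}), and $G\ge\tau$ by proposition
\ref{prop:torsion}.
\end{proof}

\section{The flips of $\overline{\calA_6}$}
To apply theorem \ref{thm:ineq}, we need to know that $\hat Y/\pm1$ accounts for
all the divisors in $Z'\cap D'$. Here primes denote transforms on $X'$, and the
subscript $1$ denotes transforms on $X_1$.

The first flip is that of the contraction defined by $12L-D$. It contracts the
first factor of $\calA_1\times\calA_5$, and is an isomorphism outside the closure
of this locus (see \cite{sb} and the references in \cite{wang}). It is analogous
to the replacement of elliptic tails of curves by cusps.

\begin{lm}\label{lm:flip}
Over the complement of a subset of codimension two in $\Apart$, the flipped locus
in $X_1$ is the bundle $\PP$ of lines in $\EE^*$. It has codimension two, and
$X_1$ is smooth along it. The intersection $Z_1\cap\PP$ is the irreducible divisor
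swept out by the hypersurfaces $T$. Near $\PP$, the normalization of
$Z_1\cap D_1$ is $\hat Y/\pm1$, and $50L_1-7D_1$ pulls back to
$L+\frac72Z-34e$.
\end{lm}
\begin{proof}
On a contracted curve, $K_X$ restricts to the bundle of modular forms of weight
$-5$. The conormal bundle of the product locus is $\EE$ tensored with the bundle
of forms of weight one. Filter the sections of $mK_X$ near the curve by their
order $j$ along the product locus. The graded pieces are
$M_{j-5m}(\op{SL}_2(\ZZ))\otimes\Sym^j\EE$. Indeed, all their elements lift by the
theorem on formal functions, because bundles of non-negative weight have no $H^1$.

So the flipped locus is defined by the terms with $j=5m$, and is $\PP$. Its ideal
is locally generated by lifts of $E_4u^4$ and $E_6u^6$, where $u$ is a coordinate
on $\EE^*$. The leading term of $F$ is the initial form of $\phi$, which gives
$Z_1\cap\PP$ by lemma \ref{lm:origin}. On $\calX$, the sections of $mK_X$ generate
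the $5m$-th power of the ideal of the zero section, for $m$ sufficiently
divisible. Hence the flip blows up the zero section, and $K_{X_1}$ pulls back to
$K_X-5e$. Finally, $50L-7D=\frac{34}5K_X+\frac15(12L-D)$.
\end{proof}

We control the later flips by discrepancies, following Tai \cite{tai} and Wang
\cite{wang}. Let $v$ be a divisorial valuation, with log discrepancy $A(v,X)$.
Write the monodromy around it as $\gamma\exp N$, with $\gamma$ of finite order
$n$. We view $N$ as a positive semidefinite rational quadratic form, and $nN$ is
integral when $N\ne0$. Let $e^{2\pi ia_1},\dots,e^{2\pi ia_6}$, with
$0\le a_i<1$, be the eigenvalues of $\gamma$ on the Lie algebra of the semiabelian
limit. Then
\begin{equation}\label{tai}
 A(v,X)\in\sum_{i\le j}\{a_i+a_j\}+\psi(N)+\ZZ_{\ge0},\qquad
 \psi(N):=v(D)=\min_Q\tr(QN).
\end{equation}
Here $Q$ runs over the positive forms whose minimum is at least one. To see this,
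note that the logarithmic Kodaira--Spencer map on $\Sym^2\EE$ is regular and
equivariant after the base change of order $n$. Its determinant computes
$A(v,X)-v(D)$.

If $N$ is integral and $\psi(N)<3$, then in a suitable basis $N$ is one of
$0$, $x_1^2$, $2x_1^2$, $x_1^2+x_2^2$, with $\psi=0,1,2,2$. Indeed, in rank at
most three the perfect cones are basic. In rank $r\ge4$ we have
$\psi(N)\ge r(\det N)^{1/r}/\gamma_r$, where $\gamma_r$ is Hermite's constant.
This exceeds $3$ except for the sum of four squares, which has $\psi=4$.

\begin{lm}\label{lm:age}
Suppose $\sum_{i\le j}\{a_i+a_j\}<3$. After possibly changing the sign of
$\gamma$, the non-zero $a_i$ form one of the lists
$$
 \emptyset,\quad(\tfrac16),\quad(\tfrac14),\quad(\tfrac13),\quad(\tfrac12),\quad
 (\tfrac16,\tfrac16),\quad(\tfrac16,\tfrac14),\quad(\tfrac1{10},\tfrac3{10}).
$$
The sum equals $5/2$ for the list $(\frac12)$, and $7\sum a_i$ for the others.
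\end{lm}
\begin{proof}
From $1-\cos2\pi x\le\frac{14}3x$ we get
$\op{Re}\left((\tr\gamma)^2+\tr\gamma^2\right)>14$. The real parts of these traces
lie in $\frac12\ZZ$. Moreover $\op{Re}\tr\gamma^2\ne\frac{11}2$, and an involution
has even trace. So we may assume that $\op{Re}\tr\gamma\ge\frac72$.

The cyclotomic factors
$\Phi_6,\Phi_4,\Phi_3,\Phi_{10},\Phi_2^2,\Phi_8,\Phi_{12},\Phi_5,\Phi_{14}$ of the
characteristic polynomial contribute $1,2,3,3,4,4,4,5,5$ to
$12-2\op{Re}\tr\gamma\le5$. Any other factor except $\Phi_1$ contributes more than
$5$. If all $a_i<\frac12$, the sum is $7\sum a_i$, and the list follows.

Suppose instead that $r$ of the $a_i$ are non-zero, and that one of them is at
least $\frac12$. The sum is at least $(6-r)\sum a_i+\sum\{2a_i\}$. Going through
the products of the factors above, we find that this is at least $3$, except for
the list $(\frac12)$. The value $3$ occurs for $(\frac16,\frac12)$ and
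$(\frac1{12},\frac7{12})$.
\end{proof}

One valuation needs separate treatment. Consider the boundary points whose abelian
part is the product of $E_i=\CC/\ZZ[i]$ and a fourfold, and whose extension class
has component $x_E=(1+i)/2$ in $E_i$. This locus is defined by the coordinates
$$
 \tau_E-i,\qquad x_E-\tfrac{1+i}2,\qquad z_1,\dots,z_4,\qquad \zeta.
$$
Here the $z_j$ are the off-diagonal periods, and $\zeta$ is the equation of $D$.
Let $v_0$ be the monomial valuation giving these coordinates the weights
$\frac12,\frac14,\frac14,\frac12$ respectively. Then $A(v_0,X)=\frac94$.

\begin{lm}\label{lm:tacnode}
We have $v_0(F)\le3$, and thus $v_0(Z)\le\frac52$.
\end{lm}
\begin{proof}
Let $(\Sigma,H)$ be a very general Nikulin surface of genus $7$, with exceptional
curves $N_1,\dots,N_8$. We first find an integral curve in $|H|$, disjoint from
the $N_i$, whose only singularity is a tacnode.

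Having local equation in $(y,x^2)^2$, at a given point and for a given direction,
imposes at most six conditions on $|H|=\PP^7$. So the curves with a tacnode or
worse at a general point move in at least four dimensions. (They cannot all have a
quadruple point, since curves of geometric genus $g$ on $\Sigma$ move in at most
$g$ dimensions.) Each member of $|H|$ has just one component other than the $N_i$.
In our family this component has geometric genus at least four. So it has
arithmetic genus at least six, and its class is $H$ or $H-N_i$.

By Knutsen's criterion \cite{knutsen}, away from the $N_j$ the class $H$ is
$3$-very ample and $H-N_i$ is $2$-very ample. This uses that $H$ has degree
divisible by $12$ on every divisor. Consequently the equisingular family would
have dimension at most three if the class were $H-N_i$, or if the singularities
were worse than a single tacnode. This gives the required curve.

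Take a general pencil through this curve, with local parameter $t$. The
discriminant vanishes to order three at $t=0$. The stable limit has an elliptic
bridge $E_i$, attached at two nodes with smoothing parameters $t^{1/4}$. The
double cover of the normalization is connected, by the Hodge index theorem on the
$K3$ cover of $\Sigma$. So the Prym varieties tend to the center of $v_0$, and the
coordinates above vanish to at least the orders given by $v_0$.

Let $\omega_1,\dots,\omega_6$ be the frame of the Hodge bundle given by the linear
forms on $\PP^5$, chosen so that only $\omega_1$ is non-zero at the tacnode. Then
$t^{1/4}\omega_1,\omega_2,\dots,\omega_6$ is a frame of the semistable Hodge
bundle. By (W3), the second derivative of $F$ along the Prym locus is a non-zero
section of $\Sym^2I_2\otimes\calO(88)$ on $|H|$. It vanishes doubly on the
discriminant, which has degree $44$. So it is a constant times the square of the
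discriminant, and in the frame $\omega_j$ it has order exactly $6$.

On the other hand, the change of frame in weight $14$ contributes $\frac{14}4$ to
this order. Differentiating in $\tau_E$ lowers $v_0$ by at most $\frac12$, and
this is compensated by $d\tau_E=O(t^{1/2})$ in the frame $\omega_j$.
Differentiating in any other period lowers $v_0$ by at most $\frac14$. Hence
$6\ge v_0(F)+\frac72-\frac12$.
\end{proof}

\begin{prop}\label{prop:flips}
Let $\Gamma\subset Z'$ be a subvariety of codimension at most three in $X'$, at
whose general point $X'\dashrightarrow X$ is not an isomorphism. Then
$X'\dashrightarrow X_1$ is an isomorphism there, and $\Gamma$ is the transform of
$Z_1\cap\PP$.
\end{prop}
\begin{proof}
If $X'$ is smooth along $\Gamma$, let $v$ be given by the blowup of $\Gamma$.
Otherwise, since $X'$ is terminal, we can choose $v$ with center $\Gamma$ and
$A(v,X')\le2$ \cite{kawamata,markushevich}. Flips increase discrepancies, so
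$A(v,X)<A(v,X')\le3$.

Since $2K_X\sim Z$, the quantity $A(v,X)+\frac12v(Z)$ is unchanged by the flips.
As $\Gamma\subset Z'$, our choice of $v$ gives
\begin{equation}\label{either}
 A(v,X)<2\qquad{\rm or}\qquad A(v,X)+\tfrac12v(Z)\ge\tfrac72.
\end{equation}
The class $\mu L-D=K_X+(\mu-7)L$ is semiample on $X'$, and $L$ is semiample on
$X$. So for a general form $f$ of weight $k=\mu b$ and vanishing order $b$, with
$b$ sufficiently divisible, the negativity lemma gives
\begin{equation}\label{gain}
 A(v,X')\ge A(v,X)+v(f)/b-\psi(N).
\end{equation}
We now go through the lists of lemma \ref{lm:age}.

\smallskip
{\em The empty list.} Here $N$ is integral of rank at most two, and the stack is
smooth at the center of $v$. So $A(v,X)=2$, and $v$ is the blowup of a subvariety
of codimension two. By theorem \ref{thm:theta} we have $v(Z)\le1$, contradicting
(\ref{either}).

\smallskip
{\em The lists of length two.} The resultants of $\Phi_6$ with $\Phi_1$ and
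$\Phi_4$, and of $\Phi_{10}$ with $\Phi_1$, are $1$. So the monodromy splits off a
principally polarized factor of dimension one in the first two cases, and of
dimension two in the third. Let $j$ be the order of $f$ in the off-diagonal
periods.

For a factor of dimension one, the leading term is an elliptic modular form of
weight $k+j$, vanishing to order at least $b$. So $j\ge12b-k$. The off-diagonal
periods have valuation at least $\frac16$, and (\ref{gain}) gives
$A(v,X')\ge\frac73+\frac16(12-\mu)>3$.

For a factor of dimension two, restrict the leading term to a general pencil of
curves of type $(2,3)$ on a quadric. This pencil has Hodge bundle
$\calO(1)^{\oplus2}$ and $20$ nodal members, so $j\ge20b-2k$. Then
$A(v,X')\ge\frac{14}5+\frac1{10}(20-2\mu)>3$.

\smallskip
{\em The list $(\frac12)$.} By (\ref{tai}), $N=0$, and $v$ is the blowup of the
fixed locus of an involution. This is the locus where the off-diagonal periods are
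either $(0,\dots,0)$ or $(\frac12,0,\dots,0)$. The first is the product locus,
treated at the end of the proof. The closure of the second meets $D$ in the points
of order two. These are not contained in $Y$, by theorem \ref{thm:theta}, since
$H^0(E\otimes\alpha)=0$ for every $\alpha$ of order two on a general curve. As all
flipping curves lie in $Z$, this locus is not affected by the flips.

\smallskip
{\em The lists $(\frac16),(\frac14),(\frac13)$.} The abelian part of the limit is
the product of an elliptic curve and a factor on which $\gamma$ acts trivially.
The component $x_E$ of the extension class in the elliptic curve is fixed by
$\gamma$. Suppose first that $x_E\ne0$, which excludes $\frac16$.

For the list $(\frac13)$, (\ref{tai}) forces $N=\frac13x_1^2$. Consider the
coefficient of $\zeta^m$ in $f$, and let $j$ be its order in $z_1,\dots,z_4$. Its
leading term is a Jacobi form in $(\tau_E,x_E)$ of weight $k+j$ and index $m$,
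vanishing to order at least $b$ at the cusp. Weak Jacobi forms of index $m$ have
weight at least $-2m$, so $j+2m\ge12b-k$. Hence $v(f)\ge\frac16(12b-k)$, and
$A(v,X')\ge\frac83+\frac16(10-\mu)>3$.

For the list $(\frac14)$, choose a basis in which $x_E=(\frac{1+i}2,0,\dots)$. The
substitution $\tau_E\mapsto-1/\tau_E$ changes the first toric period by
$x_E^2/\tau_E=\frac12$. Therefore $N\equiv\frac12x_1^2$ modulo integral forms. As
$\psi(2N)<\frac52$, we get $N=\frac12x_1^2$ and $A(v,X)=\frac94$. The coordinates
defining $v_0$ have valuation at least their weights, whose sum is $\frac94$. So
$v=v_0$, and lemma \ref{lm:tacnode} contradicts (\ref{either}).

\smallskip
In all the remaining cases, the center of $v$ lies in the product locus, and
$\gamma$ acts trivially on the five-dimensional factor. The codimension of the
image of the center in $\overline{\calA_5}$ is added in (\ref{tai}) to a sum that
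is at least $\frac76$. So this image has codimension at most one, and lemma
\ref{lm:flip} applies.

The center of $v$ on $X_1$ lies in $\PP$. It is not all of $\PP$, since
$\PP\not\subset Z_1$. Thus $3\le A(v,X_1)\le A(v,X')\le3$. So the center is a
divisor in $\PP$, and it is not affected by the later flips. As it lies in $Z_1$,
it equals $Z_1\cap\PP$.
\end{proof}

\section{The moving slope of $\calA_6$}
\begin{proof}[Proof of theorem \ref{thm:main}]
By theorem \ref{thm:theta} we have $\mu\ge50/7$. For the opposite inequality,
consider the contraction of $Z'\subset X'$. Every contracted curve $B$ has
$K_{X'}\cdot B<0$ and $(\mu L'-D')\cdot B=0$. Since $\mu>7$, it follows that
$L'\cdot B>0$ and $D'\cdot B>0$.

By proposition \ref{prop:flips}, every divisor in $Z'$ comes from a divisor in
$Z$, so $Z'$ is regular in codimension one. If the general fiber of $Z'$ were a
curve $B$, it would avoid the singularities of $Z'$ and $X'$. We would then have
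$-2=K_{Z'}\cdot B=3K_{X'}\cdot B$, which is impossible. So the fibers have
dimension at least two, and $Z'\cap D'$ is covered by contracted curves.

By proposition \ref{prop:flips} and lemma \ref{lm:flip}, outside a subset of
codimension two the normalization of $Z'\cap D'$ is an open subset of
$\hat Y/\pm1$. On this open subset, $50L'-7D'$ pulls back to $L+\frac72Z-34e$. Let
$B$ be a general complete intersection curve in a general fiber of this
normalization. Then $B$ lifts to a general complete curve in $\hat Y$, and theorem
\ref{thm:ineq} gives
$$
 0\le(50L'-7D')\cdot B=(50-7\mu)\,L'\cdot B.
$$
Hence $\mu\le50/7$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:main}]
Write the form as $F^jf$, with $f$ not divisible by $F$. By the proof of theorem
\ref{thm:theta} we have $7(k-14j)\ge50(b-2j)$, which is the first statement. By
(W1), $50L'-7D'$ is the pullback of an ample class on the minimal model. The
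sections of $n(50L'-7D')$ are the forms in $M_{50n}[7n]$, which gives the second
statement.
\end{proof}

\begin{rem}
The proof shows that there are moving linear systems of slope $50/7$, but it does
not write down any of their members other than through the minimal model program.
In particular, we do not know whether there is a form of weight $50$ and vanishing
order $7$ that is not divisible by $F$.
\end{rem}

\end{document}
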